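\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\id}{\mathrm{id}}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Superrigid groups of diffeomorphisms]{Finitely generated superrigid groups of diffeomorphisms and the bordism of their actions}
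\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every closed connected manifold $M$ we construct a finitely generated subgroup $\Lambda$ of $\Diff_0(M)$ whose smooth actions, on compact manifolds of any dimension, all extend to continuous actions of $\Diff_0(M)$. The extension and bordism problems for $\Lambda$ therefore coincide with those for the full group. We use this to compute the bordism groups of $\Lambda$ in dimensions up to $2\dim M-2$.
\end{abstract}
\maketitle

\section{Introduction}

When does a group action on a closed manifold extend over a manifold that it bounds? For a single diffeomorphism the obstruction lies in Browder's bordism groups \cite{Browder}, computed by Kreck, Melvin, Bonahon and Edmonds--Ewing \cite{Kreck, Melvin, Bonahon, EE}. Mann and Nariman \cite{MN1, MN2} proposed the same study for arbitrary groups.

\begin{defn}
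For a group $H$, let $\Delta(d,H)$ be the abelian group generated by the orientation preserving smooth actions of $H$ on closed oriented $d$-manifolds, with disjoint union as addition, modulo the boundaries of such actions on compact oriented $(d+1)$-manifolds. If $H$ is a topological group, we use continuous actions.
\end{defn}

At the opposite extreme from $\bZ$ is $\Diff_0(M)$, the identity component of the group of $C^\infty$ diffeomorphisms of a closed manifold. The extension problem for this group was raised by Ghys \cite{Ghys}, and its actions are now well understood. Hurtado \cite{Hurtado} proved that they are automatically continuous. Chen and Mann \cite{CM} showed that their orbits are built from jet bundles over configuration spaces of $M$, and answered Ghys' question. Both arguments make essential use of the whole uncountable group.

Much less is known for finitely generated groups. Using torsion and geometrization, Mann and Nariman \cite{MN2} showed that the product of two copies of Thompson's circle group acts on $T^2$ without bounding. In \cite{MN1} they remarked that $\bZ$ was the only infinite finitely generated group whose bordism groups were known and nontrivial. The basic difficulty is that one must control \emph{all} actions of a given group on an unknown manifold. We show that this can be done, in every dimension at once, for a suitable finitely generated subgroup of $\Diff_0(M)$.

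\subsection*{Results}
Throughout, $M$ is a closed connected smooth manifold of dimension $n\geq1$, and $G=\Diff_0(M)$ has the $C^\infty$ topology.

\begin{thm}[Superrigidity]\label{main}
There is a finitely generated dense subgroup $\Lambda\subset G$ with the following property. For every compact smooth manifold $N$, of any dimension and possibly with boundary, every homomorphism $\Lambda\to\Diff^\infty(N)$ extends uniquely to a continuous homomorphism $G\to\Diff^\infty(N)$. One may choose $\Lambda$ to contain any given countable subset of $G$.
\end{thm}

No invariant measure, geometric structure or dimension bound is assumed. In particular, the structure theory of \cite{CM} applies to every smooth action of $\Lambda$ on a closed manifold.

The statement is modeled on Margulis' superrigidity theorem \cite{Margulis}, with diffeomorphism groups as both ambient group and target. For lattices acting on manifolds, the classification results that we know of without further hypotheses hold only in low dimensions \cite{BFH, BRW2}. Escayola and Nyberg-Brodda \cite{EN} point out that comparable rigidity has not been available on a general manifold $M$, even for actions on $M$ itself. For the rational points of simple algebraic groups, an analogue of Theorem \ref{main} is conjectured in \cite{GC}. On one-manifolds there are earlier rigidity theorems for groups containing many elements of small support, for instance \cite{GS, MW, BMRT}.

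Applying Theorem \ref{main} to a manifold and to its boundary gives the following.

\begin{cor}\label{cor}
A continuous action of $G$ on $\partial W$ extends to a compact manifold $W$ if and only if its restriction to $\Lambda$ does. Restriction is an isomorphism $\Delta(d,G)\to\Delta(d,\Lambda)$ for every $d$.
\end{cor}

This lets us compute. Let $G_p$ be the stabilizer of a point $p\in M$, and put $\pi=\pi_0(G_p)$, which is the cokernel of $\pi_1(G)\to\pi_1(M)$. Write $\Omega_d$ for the oriented bordism group.

\begin{thm}\label{bordism}
Suppose that $M$ is oriented and $n\geq2$. For $d\leq 2n-2$,
\[ \Delta(d,\Lambda)\cong\Omega_d\oplus\Delta(d-n,\pi), \]
where the second summand is zero if $d<n$. The action on $M$ corresponds to the class of a point in $\Delta(0,\pi)$.
\end{thm}

If $M$ is simply connected or a torus, this reads $\Delta(d,\Lambda)\cong\Omega_d\oplus\Omega_{d-n}$. For $M=T^2$ we may take $\Lambda$ to contain the group of \cite{MN2}, and then $\Delta(2,\Lambda)\cong\bZ$, generated by the torus. The class of $M$ always has infinite order, which for surfaces of higher genus answers a question from \cite{MN1}.

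The proof of Theorem \ref{main} begins with a statement about the commutator subgroup $F'$ of Thompson's group $F$. It uses only one derivative.

\begin{thm}\label{thompson}
Suppose that $(F')^k$ acts by $C^1$ diffeomorphisms on a compact manifold of dimension $d<k$. Then every point is fixed by one of the $k$ factors.
\end{thm}

For related results when $d=1$, see \cite{KKR, BMRT}. We prove Theorem \ref{thompson} in Section \ref{sec:thompson}. In Section \ref{sec:support} we construct a countable subgroup $\Gamma\subset G$, and attach to any action of $\Gamma$ on $N$ a continuous map from $N$ to the finite subsets of $M$. With this map we show in Section \ref{sec:flows} that flows on $M$ induce flows on $N$, and in Section \ref{sec:extend} that these assemble into an action of $G$. Section \ref{sec:fg} adds one element to $\Gamma$ to obtain $\Lambda$, and proves Theorem \ref{bordism}.

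\section{Commuting copies of Thompson's group}\label{sec:thompson}

From now on $N$ is a compact manifold of dimension $d\geq 1$, possibly with boundary. (The case $d=0$ of our results follows by taking the product with an interval.) We embed $N$ in a Euclidean space and let $\dist$ be the induced path metric, truncated at $1$. The closed ball of radius $\xi$ about $z$ is written $N(z,\xi)$. We usually omit the name of an action from the notation.

We will use the argument behind Thurston's stability theorem \cite{Th1}.

\begin{lem}\label{thurston}
Let a group $H$ with finite generating set $T$ act on $N$ by $C^1$ diffeomorphisms, and put $\delta(z)=\max_{t\in T}\dist(tz,z)$. Suppose that $z_j\to z$ and $0<\delta(z_j)\to0$. Along a subsequence, in a chart at $z$, the limits
\[ c(g)=\lim_j\ (gz_j-z_j)/\delta(z_j)\qquad(g\in H) \]
exist, are not all zero, and satisfy $c(gg')=c(g)+Dg_z\,c(g')$. Consequently, if $g$ lies in the kernel of every finite dimensional representation of $H$, then $\dist(gz,z)=o(\delta(z))$ uniformly as $\delta(z)\to0$.
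\end{lem}

\begin{proof}
The point $z$ is fixed by $H$. Each of the quotients is bounded, so a diagonal argument gives the limits, and $c$ is nonzero on some generator. The identity follows from $gg'z_j-gz_j=Dg_z(g'z_j-z_j)+o(\delta(z_j))$. It says that $g\mapsto(Dg_z,c(g))$ is an affine representation, and the last assertion follows by compactness.
\end{proof}

Recall from \cite{CFP} that $F$ is finitely generated, and that $F'$ is simple and consists of the elements supported in the interior of $[0,1]$. Every nontrivial normal subgroup of $F$ contains $F'$. Since finitely generated linear groups are residually finite, every finite dimensional representation of $F$ kills $F'$. For a closed interval $I$ with dyadic endpoints, the subgroup $F_I$ supported in $I$ is isomorphic to $F$.

The idea of the next proof is that more than $d$ commuting random walks have a combination with zero Lyapunov exponents. Such combinations are a standard tool for higher rank actions, as in \cite{BFH}. Our use of them is in the spirit of Ledrappier's invariance principle \cite{Led}.

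\begin{proof}[Proof of Theorem \ref{thompson}]
Suppose that $y\in N$ is moved by every factor. Choose $I\subset(0,1)$ such that the copy of $F_I$ in every factor moves $y$. Choose a dyadic interval $J\subset(0,1)$ containing $I$ in its interior, and a finite generating set $T$ of $F_I$. Since $T\subset F_J'$, there is a finite set $E\subset F_J$ such that every $t\in T$ is a product of commutators $g^{-1}h^{-1}gh$ with $1,g,h,gh\in E$. Take $s_0,s_1\in F'$ sending $J$ to disjoint intervals in the interior of $I$, and set
\[ \Sigma=\{s_bu: b\in\{0,1\},\ u\in E\}. \]
We call $b$ the \emph{address} of the letter $s_bu$. Let $\delta_i$ be the function of Lemma \ref{thurston} for the copy of $T$ in the $i$th factor.

\smallskip
{\bf Step 1: a compact set on which all factors act.}
Consider the finitely many elements $\gamma=(\gamma_1,\dots,\gamma_k)$ with all $\gamma_i\in\Sigma\cup\Sigma\Sigma$. We have $\gamma_iT\gamma_i^{-1}\subset F_I'$. Since $\gamma^{-1}$ is Lipschitz, Lemma \ref{thurston} gives $\delta_i(z)=o(\delta_i(\gamma z))$ as $\delta_i(\gamma z)\to0$. So for small $\eta>0$ the compact set
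\[ Y=\{z:\delta_i(z)\geq\eta\text{ for all }i\} \]
contains $y$ and satisfies $\gamma Y\subset Y$ for all these $\gamma$.

Let $\mu_i$ be the uniform measure on the copy of $\Sigma$ in the $i$th factor. An integer vector $m\in[L,2L]^k$ is a sum of $L$ vectors in $\{1,2\}^k$. Hence the convolution of $\mu_1^{*m_1}*\dots*\mu_k^{*m_k}$ with the point mass at $y$ is supported in $Y$. Averaging over these $m$ and letting $L\to\infty$ gives a probability measure $\nu$ on $Y$ with $\mu_i*\nu=\nu$ for all $i$. We choose $\nu$ extremal among such measures.

\smallskip
{\bf Step 2: a direction with small exponents.}
Let $\omega=(\omega_1,\dots,\omega_k)$ be a tuple of sequences in $\Sigma$, let $\sigma_i$ shift $\omega_i$, and set
\[ \Phi_i(\omega,z)=(\sigma_i\omega,\ \omega_i(0)z), \]
where $\omega_i(0)$ acts through the $i$th factor. For one-sided sequences, these commuting maps preserve the product of the uniform Bernoulli measure with $\nu$. They are jointly ergodic. Indeed, by the random ergodic theorem \cite{Kifer} for $\Phi_1\cdots\Phi_k$, an invariant set depends only on $z$, and then the restriction of $\nu$ to it is stationary.

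Pass to the natural extension. This is an ergodic action $\Phi$ of $\bZ^k$ on $(\Sigma^\bZ)^k\times N$, preserving a measure $\hat\nu$. Under $\hat\nu$, the point $z$ has law $\nu$. The letters $\omega_i(j)$ with $j\geq0$ are uniform, and are independent of each other, of $z$, and of the letters with $j<0$. Write $\Phi^m(\omega,z)=(\sigma^m\omega,\gamma_m(\omega)z)$, and
\[ \psi_m(\omega,z)=\log\max\big(\|D\gamma_m(\omega)_z\|,\ \|(D\gamma_m(\omega)_z)^{-1}\|\big)\geq0. \]

The higher rank Oseledets theorem \cite[Theorem 2.4]{BRW1} provides at most $d$ linear functionals $\chi_j$ on $\bR^k$ such that, for each $m$, the Lyapunov exponents of this cocycle over $\Phi^m$ are the numbers $\chi_j(m)$. Thus $\frac1R\int\psi_{Rm}\,d\hat\nu\to\max_j|\chi_j(m)|$. As $k>d$, the $\chi_j$ have a nontrivial common kernel. Fix $\theta>0$ with
\[ 6\theta<\frac{\log2}{d|E|}. \]
Taking a large multiple of an integer vector whose direction is close to the kernel, we find $m\neq0$ with $\int\psi_m\,d\hat\nu\leq\theta\ell/(2|\Sigma|^2)$, where $\ell=\max_i|m_i|$. After renumbering and changing sign, $m_1=\ell$. The first component of $\gamma_{Rm}(\omega)$ is then $\omega_1(R\ell-1)\cdots\omega_1(0)$, and the other components do not involve $\omega_1$.

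Call $x$ \emph{good} if $\sum_{j<R}\psi_m(\Phi^{jm}x)\leq\theta\ell R$ for all $R\geq1$. By the maximal ergodic theorem, the points that are not good have measure at most $1/(2|\Sigma|^2)$. The function $\gamma_m$ takes finitely many values, each with uniformly continuous derivative. Composing $R$ of these, we get $r>0$ with the following property. If $(\omega,z)$ is good, $\gamma=\gamma_{Rm}(\omega)$, $\lambda=e^{2\theta\ell R}$ and $\lambda\xi\leq r$, then
\begin{equation}\label{lip}
\gamma N(z,\xi)\subset N(\gamma z,\lambda\xi),\qquad \gamma^{-1}N(\gamma z,\xi)\subset N(z,\lambda\xi).
\end{equation}

\smallskip
{\bf Step 3: pigeonhole.}
For $x=(\omega,w)$ and $s\in\Sigma$, let $x^s$ be the result of replacing $\omega_1(0)$ by $s$. If $x$ has law $\hat\nu$, the law of $x^s$ is at most $|\Sigma|\hat\nu$. So with probability at least $1/2$, all the points $\Phi_1(x^s)$ are good. By Fubini's theorem, we may fix $w\in Y$ and all of $\omega$ except the addresses of $\omega_1(1),\omega_1(2),\dots$, so that this event still has probability at least $1/2$.

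For each $R$ we obtain at least $2^{\ell R-1}$ elements $\gamma=\gamma_{Rm}(\sigma_1\omega)$, each satisfying \eqref{lip} at all the points $z=s_0uw$, $u\in E$. Here and below, $s_0$ and $E$ act through the first factor. These elements agree in the other factors. Their first components send $J$ to pairwise disjoint intervals, as one sees by looking at the last letter in which two words differ.

The manifold $N^E$ has dimension $d|E|$. So two of our elements, $\gamma$ and $\gamma'$, satisfy
\[ \dist(\gamma s_0uw,\gamma's_0uw)\leq\tau:=C\,2^{-\ell R/(d|E|)}\quad\text{for all }u\in E, \]
where $C$ denotes constants independent of $R$. By the choice of $\theta$, $\lambda^3\tau\to0$ as $R\to\infty$. The element $v=(\gamma s_0)^{-1}\gamma's_0$ lies in the first factor, and $vJ\cap J=\emptyset$. By \eqref{lip}, $v$ and $v^{-1}$ map $N(uw,\xi)$ into $N(uw,C\lambda(\lambda\xi+\tau))$ whenever the latter radius is at most $r$.

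Suppose that $1,g,h,gh\in E$, and let $u\in\{1,h\}$. Then $gv(uw)$ is within $C\lambda\tau$ of $guw$, so $v^{-1}gv(uw)$ is within $C\lambda^3\tau$ of $guw$. But $v^{-1}gv$ commutes with $h$, since their supports are disjoint. Letting $R\to\infty$ gives $hgw=ghw$. Therefore $T$ fixes $w$, contradicting $w\in Y$.
\end{proof}

\section{A countable subgroup and its support map}\label{sec:support}

For $V\subset M$ open, let $G_V$ be the group of diffeomorphisms isotopic to the identity through an isotopy compactly supported in $V$. For a subgroup $\Gamma$, put $\Gamma_V=\Gamma\cap G_V$. We write $X^t=\exp(tX)$ for the flow of a vector field, and ``supported in $V$'' always means compactly supported.

\subsection*{Local models}
Let $B_r=(-r,r)^n$, $U=B_9$ and $q=(5,0,\dots,0)$. Fix the following objects, all supported in $U$:
\begin{itemize}
\item vector fields $\tau_1,\dots,\tau_n$ equal to $\partial_1,\dots,\partial_n$ on $\bar B_8$;
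\item the time one map $a$ of a flow, with $a(x)=(x+q)/2$ on $\bar B_5$;
\item the time one map $\phi$ of a vector field equal to $(5-x_1)^2\partial_1$ on $\bar B_5$.
\end{itemize}
The cubes $a^i\bar B_1$, $i\geq0$, are disjoint and converge to $q$. The map $\phi$ adds $1$ to $1/(5-x_1)$, so the boxes $\phi^i\bar B_3$, $i\geq0$, lie in disjoint slabs of $\bar B_5$. If $X$ is supported in $B_1$, each $C^r$ norm of $\phi^i_*X$ grows polynomially in $i$. Hence $\sum_{i\geq0}K^{-i}\phi^i_*X$ is smooth for every $K\geq2$.

Fix a countable $C^\infty$-dense family of embeddings $\bar U\to M$, which we call \emph{charts}, and transport these objects to $M$ by each of them. Every finite subset of $M$ lies in the cube $B_{1/4}$ of some chart. For a single point, the image of the chart can be taken arbitrarily small.

We also need a standard kind of approximation by rescaled bump functions.

\begin{lem}\label{bumps}
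For each $m\geq1$ there are a finite set $\mathcal E_m\subset C_c^\infty(B_{1/2})$ and a constant $C_m$ such that every $f\in C_c^\infty(B_{1/2})$ is a $C^\infty$ limit of finite sums
\[ \sum c\,\eta(2^j(x-v)),\qquad c\in\bQ,\quad \eta\in\mathcal E_m,\quad j\geq0,\quad v\in\bQ^n\cap B_{1/2}, \]
in each of which the terms with a given $j$ satisfy $\sum|c|\leq C_m2^{(n-m)j}\|f\|_{C^m}$.
\end{lem}

\begin{proof}
Take $\vartheta\in C_c^\infty(-\frac12,\frac12)$ with integral $1$ and vanishing moments of orders $1,\dots,m-1$. Then $2\vartheta(2x)-\vartheta(x)$ is the $m$th derivative of a function supported in the same interval. Put $\zeta(x)=\prod_k\vartheta(x_k)$, and write $\eta_{(j)}(x)=2^{nj}\eta(2^jx)$. Telescoping the product gives $\zeta_{(1)}-\zeta=\sum_k\partial_k^m\eta^k$ with $\eta^k\in C_c^\infty(B_{1/2})$. Hence
\[ \zeta_{(i)}*f=\zeta*f+\sum_{j<i}2^{-mj}\sum_k\eta^k_{(j)}*\partial_k^mf. \]
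The left side tends to $f$ in $C^\infty$. Replace the convolutions on the right by fine Riemann sums with rational data.
\end{proof}

For each $m$ and each vector field $X$ supported in $B_{1/2}$, fix a sequence $X_{m,i}\to X$ by applying the lemma to the components of $X$. These fields are supported in $B_1$.

\subsection*{The group $\Gamma$}
Let $\widetilde G$ be the universal cover of $G$. We use the following facts (see \cite{Th2, Banyaga}). The group $G_V$ is generated by the groups $G_{V'}$, for $V'$ in any open cover of $V$. It is simple when $V$ is nonempty and connected. The group $\widetilde G$ is perfect.

It follows that $\widetilde G$ is generated by one-parameter subgroups. Indeed, they generate a normal subgroup that surjects onto $G$, so the quotient by it is abelian. Also, $F'$ acts faithfully and smoothly on an interval with compact supports, by Ghys and Sergiescu \cite{GS}. Letting it act on the radial coordinate of an annulus embeds $F'$ in every nontrivial $G_V$.

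\begin{prop}\label{gamma}
Every countable subset of $G$ lies in a countable dense subgroup $\Gamma$ for which there is a countable dense $\bQ$-subspace $\fg\subset\Vect(M)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The space $\fg$ is $\Gamma$-invariant, $\exp\fg\subset\Gamma$, and the preimage of $\Gamma$ in $\widetilde G$ is generated by the paths $(X^t)_{t\in[0,1]}$, $X\in\fg$.
\item For every open cover of an open set $V$, the groups $\Gamma_{V'}$ with $V'$ in the cover generate $\Gamma_V$. If $V$ is nonempty and connected, $\Gamma_V$ is simple and contains a copy of $F'$.
\item For every compact subset of an open set $V$, there is $\chi\in C_c^\infty(V)$ equal to $1$ near it, with $\chi\fg\subset\fg$.
\item In every chart, $a,\phi\in\Gamma$, and $\fg$ contains the fields $\tau_k$ and $\eta\partial_k$ for $\eta\in\bigcup_m\mathcal E_m$. It contains $\sum_iK^{-i}\phi^i_*X$ for all integers $K\geq2$ and all $X\in\fg$ supported in $B_1$.
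\item In every chart, each sequence of one of the forms
\begin{align*}
&\exp(-X-X')\big(\exp(X/i)\exp(X'/i)\big)^i&&(X,X'\in\fg\text{ supported in }B_1),\\
&\exp(-tX)\exp(tX_{m,i})&&(X\in\fg\text{ supported in }B_{1/2},\ t\in\bQ,\ m\geq1)
\end{align*}
has a subsequence $(g_i)_{i\geq0}$ such that $\prod_ia^ig_ia^{-i}$ belongs to $\Gamma$ and is within $1/2$ of the identity in the $C^1$ norm of the chart.
\end{enumerate}
\end{prop}

\begin{proof}
Isotopies have compact support, so it suffices to arrange (b) and (c) for open sets that are finite unions of images of charts, and for finite covers by such sets. There are countably many of these. The group $\pi_1(G)$ is countable, as $G$ is separable, metrizable and locally contractible. The sequences in (e) tend to the identity in $C^\infty$, the first by Trotter's formula. So a sufficiently sparse subsequence has a smooth product close to the identity.

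Now start with countable dense subsets of $G$ and $\Vect(M)$, together with the given subset. Each condition asks, for countably many choices of data already present, that we add countably many diffeomorphisms or vector fields. These exist by the facts above. For example, for simplicity of $\Gamma_V$ we add, for each pair of nontrivial elements, conjugators in $G_V$ that express one as a product of conjugates of the other and its inverse. Repeat this countably often, closing under the group and vector space operations at each stage, and take the union.
\end{proof}

The fields $X_{m,i}$ lie in $\fg$. Indeed, for rational $v\in B_{1/2}$ the map $x\mapsto v+2^{-j}x$ agrees on $B_1$ with
\begin{equation}\label{affine}
\tau_n^{w_n}\cdots\tau_1^{w_1}a^j
\end{equation}
for suitable rational numbers $|w_k|\leq6$.

\subsection*{The support map}
Let $\Gamma$ act on $N$ by $C^1$ diffeomorphisms. Define
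\[ S(y)=\{p\in M:\ \Gamma_V\text{ moves }y\text{ for every open }V\ni p\}. \]
This plays the role of the finite set associated to an orbit in \cite{CM}. It is closed, and $S(\gamma y)=\gamma S(y)$. By (b),
\begin{equation}\label{local}
\Gamma_{M\setminus S(y)}\text{ fixes }y.
\end{equation}

\begin{prop}\label{support}
Each $S(y)$ has at most $d$ points. For every open $V\subset M$, the sets $\{y:S(y)\cap V\neq\emptyset\}$ and $\{y:S(y)\subset V\}$ are open.
\end{prop}

Thus $\{y:S(y)\neq\emptyset\}$ is open and closed, and on it $S$ is uniformly continuous for the Hausdorff distance.

\begin{proof}
Suppose that $S(y)$ has $d+1$ points, and surround them by disjoint connected open sets $V_i$. By simplicity, $\Gamma_{V_i}$ is generated by copies of $F'$, so one of these moves $y$. This contradicts Theorem \ref{thompson}.

The first set is open because it consists of the points moved by $\Gamma_V$. If the second is not, there are $y_j\to y$ such that $S(y_j)$ converges to a finite set $S_\infty$ containing a point $p\notin S(y)$. Choose a chart with $p\in B_1$ and with $\bar U$ disjoint from $S(y)$ and from $S_\infty\setminus\{p\}$. For large $j$, the set $S(y_j)\cap U$ is nonempty and lies in $B_1$. By equivariance of $S$, $\phi$ moves $y_j$.

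Write $\phi=t_1\cdots t_l$ with each $t_i$ in $\Gamma_{B_2}$ or $\Gamma_{U\setminus\bar B_1}$, and let $H=\langle t_1,\dots,t_l\rangle$. The group $\Gamma_U$ fixes $y$. It acts trivially on $T_yN$, since it is simple and contains $F$. Lemma \ref{thurston} therefore gives a nonzero homomorphism $c:H\to\bR^d$. By \eqref{local}, $c$ vanishes on $H\cap\Gamma_{U\setminus\bar B_1}$. But for each $i$ this subgroup contains $t_i$ or $\phi t_i\phi^{-1}$. So $c=0$, a contradiction.
\end{proof}

If $X,X'\in\fg$ agree near $S(y)$, then for small rational $t$ the element $(X')^{-t}X^t$ is isotopic to the identity away from a fixed neighborhood of $S(y)$. Hence $X^t$ and $(X')^t$ act in the same way on a fixed neighborhood of $y$. We refer to this as \emph{locality}. With (c), it allows us to cut off vector fields away from $S(y)$.

\section{Flows}\label{sec:flows}

In this section and the next, $\Gamma$ acts on $N$ by $C^\infty$ diffeomorphisms. We regard diffeomorphisms of $N$ as maps to the ambient Euclidean space in order to take norms.

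\begin{prop}\label{flows}
For every $X\in\fg$ there is a smooth vector field $\widehat X$ on $N$, tangent to the boundary, such that $X^t$ acts as $\exp(t\widehat X)$ for all $t\in\bQ$.
\end{prop}

The main step is the following estimate. We place smaller and smaller times of the flow along the boxes $\phi^iB_1$, inside a single diffeomorphism. A volume argument shows that far along the chain this diffeomorphism acts almost trivially. A Baumslag--Solitar type relation then turns this into exponential decay, as in \cite{McCarthy, BMNR}.

\begin{lem}\label{holder}
For every $X\in\fg$ there is $C$ such that $\dist(X^{2^{-j}}z,z)\leq C2^{-j/2}$ for all $z\in N$ and $j\geq0$.
\end{lem}

\begin{proof}
Call $y$ \emph{regular} if, for every $X\in\fg$, such an estimate holds on some neighborhood of $y$. By compactness it suffices to show that all points are regular. We use downward induction on $l=|S(y)|\leq d$. If $l=0$, a neighborhood of $y$ is fixed by $\Gamma$. So let $S(y)=\{p_1,\dots,p_l\}$ with $l\geq1$, and assume that all points with larger support are regular.

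By locality, we may replace $X$ by a sum of fields with small disjoint supports around the $p_j$, and treat these one at a time. So assume that $X$ is supported in the cube $B_1$ of a chart with $p_1\in B_1$ and $p_2,\dots,p_l\notin\bar U$. Let $L\geq2$ be a Lipschitz constant for $\phi^{\pm1}$ on $N$, and let $K$ be a power of $2$ with $K^{1/2}\geq2L^2$. Put
\[ Y=\sum_{i\geq0}K^{-i}\phi^i_*X,\qquad O=\{w\in N:S(w)\subset B_3\cup(M\setminus\bar U)\}. \]
The set $O$ is open. For $w\in O$, the field $Y-K^{-i}\phi_*^iX$ is supported away from $S(\phi^iw)$, and it commutes with $\phi^i_*X$. So \eqref{local} gives
\begin{equation}\label{chain}
Y^t\phi^iw=\phi^iX^{tK^{-i}}w\qquad(w\in O,\ t\in\bQ,\ i\geq0).
\end{equation}
Let $f$ be the diffeomorphism of $N$ given by $Y^1$, and let $u=f-\id$.

Choose open sets $V_j\ni p_j$, $j\geq2$, whose closures are disjoint from each other and from $\bar U$. Let $E\subset O$ be the compact set of those $w$ for which $S(w)$ is contained in $\bar B_2\cup\bigcup_j\bar V_j$ and meets $\bar B_1$ and every $\bar V_j$. Choose a compact neighborhood $A$ of $y$ such that, for $w\in A$, the set $S(w)$ is contained in $B_1\cup\bigcup_jV_j$ and meets each of these $l$ sets. Then $A\subset E$.

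\begin{claim*}
Both $u$ and $Du$ tend to zero uniformly on $\phi^iA$ as $i\to\infty$.
\end{claim*}

The sets $\phi^iE$ are pairwise disjoint, as one sees from their supports. So their volumes tend to zero, and there are $r_i\to0$ such that every point of $\phi^iE$ is within $r_i$ of the frontier of $\phi^iE$ in $N$. Given $w\in A$, take such a point $z=\phi^iz_0$ near $\phi^iw$, with $z_0$ in the frontier of $E$. Since $u$ and $Du$ are uniformly continuous, it is enough to estimate them at $z$.

The map $\phi$ does not move the $\bar V_j$. By uniform continuity of $S$, for all large $i$, independently of $w$, the part of $S(z_0)$ outside $\bar U$ lies in $\bigcup_jV_j$ and meets every $V_j$. Since $z_0$ is not an interior point of $E$, Proposition \ref{support} leaves two cases.

{\bf Case 1: $S(z_0)$ misses $B_1$.} Then it misses the support of $X$. By \eqref{local} and \eqref{chain}, $f$ is the identity near $z$.

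{\bf Case 2: $S(z_0)$ meets $\partial B_2$.} The points of $E$ with this property form a compact set $Z$. Their supports meet $\bar B_1$, $\partial B_2$ and every $\bar V_j$, so have at least $l+1$ elements. By induction these points are regular. Hence there are $r,C>0$ such that the $r$-neighborhood of $Z$ lies in $O$, and $X^{K^{-i}}$ moves its points by at most $CK^{-i/2}$. By \eqref{chain}, $|u|\leq CL^iK^{-i/2}$ on $N(z,rL^{-i})$. As $u$ is a fixed $C^2$ map, Taylor's formula gives
\[ \|Du_z\|\leq C'(L^{2i}K^{-i/2}+L^{-i}), \]
which tends to zero. This proves the claim.

\smallskip
For $x\in\phi^iA$ we have $f^Kx-x=\sum_{j<K}u(f^jx)$. By the claim and uniform continuity, this equals $Ku(x)+o(|u(x)|)$ uniformly as $i\to\infty$. So for large $i$,
\[ \dist(f^Kx,x)\geq\tfrac K2\,\dist(fx,x). \]
Fix $w\in A$ and set $e_i=\dist(f\phi^iw,\phi^iw)$. Equation \eqref{chain} gives $f^K\phi^{i+1}w=\phi f\phi^iw$, so $\frac K2e_{i+1}\leq Le_i$ for large $i$. Using \eqref{chain} again,
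\[ \dist(X^{K^{-i}}w,w)\leq L^ie_i\leq C(2L^2/K)^i\leq CK^{-i/2}, \]
with $C$ independent of $w$. Every $2^{-j}$ has the form $bK^{-i}$ with $b$ an integer and $1\leq b<K$. Iterating $b$ times gives the required estimate on a smaller neighborhood of $y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flows}]
Let $f_t$ denote the action of $X^t$. We first show that for every $s$,
\begin{equation}\label{growth}
\|f_{2^{-j}}\|_{C^s}\leq C_s2^{j/4}.
\end{equation}
It suffices to do so near a given $y\in N$, for large $j$. Choose a chart with $S(y)\subset B_1$. By locality we may assume that $X$ is supported in $B_1$. Equation \eqref{chain} holds for any power $K$ of $2$, and shows that $f_{bK^{-i}}=\phi^{-i}Y^b\phi^i$ near $y$. For $1\leq b<K$, the chain rule bounds the $C^s$ norm of this map by $C\,L_s^i$, where $C$ may depend on $K$ but $L_s$ does not. Taking $K\geq L_s^4$ proves \eqref{growth}.

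The interpolation inequality $\|u\|_{C^r}\leq C\|u\|_{C^0}^{1/2}\|u\|_{C^{2r}}^{1/2}$ and Lemma \ref{holder} now give
\[ \|f_{2^{-j}}-\id\|_{C^r}\leq C'_r2^{-j/8}\quad\text{for every }r. \]
These bounds are summable. A small positive dyadic number is a sum of distinct small powers of $2$, so $f_t\to\id$ in $C^\infty$ as $t\to0$ through dyadic numbers. Hence $t\mapsto f_t$ extends from the dyadic numbers to a continuous one-parameter subgroup of $\Diff^\infty(N)$.

Such a subgroup is the flow of a smooth field $\widehat X$. Indeed, for small $\epsilon$ the average $\Psi=\frac1\epsilon\int_0^\epsilon f_s\,ds$ is an embedding, and $\frac d{dt}\Psi\circ f_t=\frac1\epsilon(f_\epsilon-\id)\circ f_t$. Finally, comparing dyadic times shows that $m\widehat{X/m}=\widehat X$ for every integer $m\geq1$. This gives the statement for all rational $t$.
\end{proof}

By construction, $\widehat{cX}=c\widehat X$ for $c\in\bQ$, and $\widehat{\gamma_*X}=\gamma_*\widehat X$ for $\gamma\in\Gamma$. By locality, $\widehat X(y)$ depends only on the germ of $X$ along $S(y)$.

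\section{Extending the action}\label{sec:extend}

We next show that $X\mapsto\widehat X$ is linear and continuous. Condition (e) enters through the following lemma.

\begin{lem}\label{limits}
Let $(g_i)$ be a subsequence as in Proposition \ref{gamma}\textup{(e)}. Then $g_iy\to y$ for every $y\in N$ with $S(y)\subset B_1$.
\end{lem}

\begin{proof}
Let $\beta=\prod_ia^ig_ia^{-i}$. This map, and the product with one factor omitted, are joined to the identity by straight line isotopies, which do not enlarge supports. So \eqref{local} gives $\beta a^iy=a^ig_iy$, and shows that $\beta$ fixes the open set of points whose support misses $\bar B_5$.

That set contains $y_i=\tau_1^{7\cdot2^{-i}}a^iy$, whose support lies in $\{x_1>5\}$. By Proposition \ref{flows}, $\dist(y_i,a^iy)\leq C2^{-i}$. The action of $\beta$ is smooth and is the identity near $y_i$, so Taylor's formula gives $\dist(\beta a^iy,a^iy)\leq C_m2^{-mi}$ for every $m$. If $L$ is a Lipschitz constant for $a^{-1}$, then $\dist(g_iy,y)\leq C_mL^i2^{-mi}$. Choose $2^m>L$.
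\end{proof}

\begin{prop}\label{lie}
The map $X\mapsto\widehat X$ extends to a continuous homomorphism of Lie algebras $\Vect(M)\to\Vect(N)$.
\end{prop}

\begin{proof}
{\bf Additivity.} Let $X,X'\in\fg$ and $y\in N$. Choose a chart with $S(y)\subset B_1$. By locality we may assume that $X$ and $X'$ are supported in $B_1$. For rational $t$, apply Lemma \ref{limits} to the first sequence in (e) for $tX$ and $tX'$. Together with Trotter's formula on $N$, it gives
\[ \exp(t\,\widehat{X+X'})y=\exp(t(\widehat X+\widehat{X'}))y. \]
Differentiating at $t=0$ proves additivity.

{\bf Continuity.} Fix a chart and $r\geq1$. Let $L_r$ be the norm of $a_*$ on $C^r$ vector fields on $N$, and choose $m$ with $2^{m-n}>2L_r$. The elements $\tau_k^w$ with $|w|\leq6$ act with bounded norms, by Proposition \ref{flows}. The field $\eta(2^j(x-v))\partial_k$ is $2^j$ times the image of $\eta\partial_k$ under \eqref{affine}. For $\eta\in\mathcal E_m$, it therefore induces a field on $N$ of $C^r$ norm at most $C(2L_r)^j$. By additivity and Lemma \ref{bumps}, every $X\in\fg$ supported in $B_{1/2}$ satisfies
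\[ \|\widehat{X_{m,i}}\|_{C^r}\leq C\sum_{j\geq0}2^{(n-m)j}(2L_r)^j\|X\|_{C^m}\leq C'\|X\|_{C^m}. \]
The constants do not depend on $X$ or $i$. So for small $t$, uniformly in $i$,
\[ \|\exp(t\widehat{X_{m,i}})-\id\|_{C^r}\leq C''|t|\,\|X\|_{C^m}. \]
For each rational $t$, Lemma \ref{limits} says that a subsequence of these maps converges pointwise to $\exp(t\widehat X)$ on the open set $\{y:S(y)\subset B_1\}$. By Arzel\`a--Ascoli, the limit obeys the same bound there in $C^{r-1}$. Dividing by $t$ and letting $t\to0$ bounds the $C^{r-1}$ norm of $\widehat X$ on this set by $C''\|X\|_{C^m}$.

An arbitrary $X\in\fg$ can be multiplied by a fixed cutoff supported in $B_{1/2}$ without changing $\widehat X$ on $\{y:S(y)\subset B_{1/4}\}$. Finitely many of these open sets, for various charts, cover $N$. So for each $r$ there are $m$ and $C$ with $\|\widehat X\|_{C^{r-1}}\leq C\|X\|_{C^m}$ for all $X\in\fg$. Our map therefore extends continuously, and $\bR$-linearly, to $\Vect(M)$.

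{\bf Brackets.} For $X,X'\in\fg$ and rational $t$, equivariance gives $\widehat{(X^t)_*X'}=\exp(t\widehat X)_*\widehat{X'}$. Differentiating at $t=0$ shows that the bracket is preserved on $\fg$, and hence everywhere.
\end{proof}

\begin{thm}\label{countable}
Every homomorphism $\rho:\Gamma\to\Diff^\infty(N)$ extends to a continuous homomorphism $\bar\rho:G\to\Diff^\infty(N)$.
\end{thm}

\begin{proof}
We integrate the homomorphism of Proposition \ref{lie} in the usual way (see \cite[\S8]{Milnor}). To a smooth path in $G$ starting at the identity, with velocity field $X_t$, assign the time one map of $\widehat{X_t}$. The velocity fields of a two-parameter family satisfy the Maurer--Cartan equation, which is preserved by a continuous homomorphism of Lie algebras. So this map depends only on the homotopy class of the path, and we obtain a continuous homomorphism $\widetilde G\to\Diff^\infty(N)$.

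On the paths $(X^t)_{t\in[0,1]}$ with $X\in\fg$, it agrees with $\rho$. By (a), it agrees with $\rho$ on the whole preimage of $\Gamma$. In particular it kills $\pi_1(G)$, and descends to the required extension.
\end{proof}

By density and continuity, the support map is equivariant under $\bar\rho(G)$. Likewise, for every $X\in\Vect(M)$, the vector $\widehat X(y)$ depends only on the germ of $X$ along $S(y)$.

\section{Finite generation}\label{sec:fg}

It remains to enlarge $\Gamma$ to a finitely generated group without creating new actions. We store a generating set in one diffeomorphism, following Calegari--Freedman, Avila and Militon \cite{CF, Avila, Militon}. We then arrange a relation that determines how this diffeomorphism must act.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r\in G$ and a chart such that the sets $r^j\bar U$, $0\leq j\leq5$, are disjoint and $r^6$ is the identity on $U$. For $n\geq2$ one can cut off a rotation through $\pi/3$, and for $n=1$ one can rotate the circle. Let $\Gamma$ be given by Proposition \ref{gamma}, containing $r$ and the prescribed countable set.

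Take a small cube $V\subset B_1$ and $c,c'\in\Gamma_{B_1}$ such that $V$, $cV$ and $c'V$ are disjoint. Enumerate the elements $X_0,X_1,\dots$ of $\fg$ supported in $V$. Choose positive integers $n_i$ so large that $Z=\sum_ia^i_*X_i/n_i$ converges in $C^\infty$. The fields $Z_j=r^j_*Z$, $0\leq j\leq 5$, have disjoint supports, and $r^6_*Z=Z$. Define
\[ h=\exp(Z_0+Z_1-Z_3-Z_4),\qquad\Lambda=\langle\Gamma,h\rangle. \]
The polynomial identity $(1-x+x^2)(1+x-x^3-x^4)=1-x^6$ gives
\begin{equation}\label{relation}
h\cdot r^2hr^{-2}=rhr^{-1}.
\end{equation}

{\bf The group $\Lambda$ is finitely generated.} Let $\Lambda_0=\langle h,a,c,c'\rangle$ and $e_i=\exp(X_i/n_i)$. The $e_i$ generate a nontrivial normal subgroup of $\Gamma_V$, so they generate $\Gamma_V$. The map $a^{-i}ha^i$ preserves $B_1$ and agrees there with $e_i$. Taking commutators with $c$ and $c'$ shows that $\Lambda_0$ contains
\[ e_i\cdot ce_i^{-1}c^{-1}\qquad\text{and}\qquad e_i\cdot c'e_i^{-1}c'^{-1}. \]
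Given $g,g'\in\Gamma_V$, the group $\Lambda_0$ thus contains an element supported in $V\cup cV$ that equals $g$ on $V$, and one supported in $V\cup c'V$ that equals $g'$ on $V$. Their commutator is $[g,g']$. As $\Gamma_V$ is perfect, $\Gamma_V\subset\Lambda_0$. Finitely many $\Gamma$-translates of $V$ cover $M$. By (b), the translating elements and $\Lambda_0$ generate $\Lambda$.

{\bf Actions of $\Lambda$ extend.} Let $\rho:\Lambda\to\Diff^\infty(N)$ be a homomorphism, and let $\bar\rho$ be the continuous extension of $\rho|_\Gamma$. We must show that $\kappa=\bar\rho(h)^{-1}\rho(h)$ is the identity.

Let $Q=\{r^jq:0\leq j\leq5\}$. Outside any neighborhood of $Q$, the map $h$ agrees with an element of $\Gamma$ obtained by truncating the sum defining $Z$. So if $g\in\Gamma_{M\setminus Q}$, then $hgh^{-1}\in\Gamma$. The homomorphisms $\rho$ and $\bar\rho$ agree on both $g$ and $hgh^{-1}$, so $\kappa$ commutes with $\rho(g)$. Therefore $\kappa$ preserves $\widehat X$ whenever $X\in\fg$ vanishes near $Q$.

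The open set $N_Q=\{y:S(y)\cap Q=\emptyset\}$ is dense. Indeed, if $X\in\fg$ has no zero in $Q$, then for any $y$ we have $\exp(t\widehat X)y\in N_Q$ for all small $t\neq0$. Let $y$ lie in the dense set $N_Q\cap\kappa^{-1}N_Q$. Any $X\in\fg$ agrees near $S(y)\cup S(\kappa y)$ with an element of $\fg$ vanishing near $Q$. By locality, $D\kappa(\widehat X(y))=\widehat X(\kappa y)$. It follows that $\kappa$ preserves every $\widehat X$. Hence it commutes with $\rho(\Gamma)$, and so with $\bar\rho(G)$.

Consequently $\rho(r^jhr^{-j})=\bar\rho(r^jhr^{-j})\kappa$ for all $j$. Applying $\rho$ and $\bar\rho$ to \eqref{relation} gives $\kappa^2=\kappa$, so $\kappa=\id$. The extension is unique because $\Lambda$ is dense.
\end{proof}

\subsection*{Application to the bordism problem}
Assume now that $M$ is oriented and $n\geq2$. Let $\widetilde M=G/G_p^0$, where $G_p^0$ is the identity component of $G_p$. This is a regular cover of $M$ with deck group $\pi$, and $G$ acts on it. Fix a volume form on $M$. Given an action of $\pi$ on a compact manifold $P$, and a $\pi$-invariant vector field $\Xi$ on $P$ tangent to the boundary, let $G$ act on
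\[ M(P,\Xi)=(\widetilde M\times P)/\pi\qquad\text{by}\qquad g(x,z)=\big(gx,\ \exp(\log\mathrm{Jac}\,g(x)\,\Xi)z\big). \]
The next lemma is a variant, for manifolds with boundary, of the bundle theorem of \cite{CM}.

\begin{lem}\label{bundle}
Let $G$ act continuously by smooth diffeomorphisms on a compact manifold $W$. Suppose that $\dim W\leq2n-2$, or that $\dim W=2n-1$ and $W$ has no closed component. Then $W=W_0\sqcup W_1$, where $G$ acts trivially on $W_0$, and $W_1\cong M(P,\Xi)$ with $P=\{y:S(y)=\{p\}\}$.
\end{lem}

\begin{proof}
If $\widehat X(y)=0$, then $X$ vanishes on $S(y)$, by equivariance. So $n|S(y)|\leq\dim W$, and $|S(y)|\leq1$. Let $W_0$ and $W_1$ be the open and closed sets where $|S|=0$ and $|S|=1$. Take coordinates centered at $p$. The flows of the commuting fields $\widehat{\partial_1},\dots,\widehat{\partial_n}$ identify a neighborhood of $P$, topologically, with the product of $P$ and a neighborhood of $p$.

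Let $\fp$ be the Lie algebra of fields vanishing at $p$, and let $\fp'\subset\fp$ consist of those whose derivative at $p$ has trace zero. For $y\in P$, put $\fp_y=\{X:\widehat X(y)=0\}$. This is a subalgebra of $\fp$ of codimension at most $\dim W-n$. The map $X\mapsto\widehat X(y)$ is a distribution supported at $p$, so it depends on a finite jet. We may therefore treat the traceless linear fields as a subalgebra $\fsl_n\subset\fp$. Recall that proper subalgebras of $\fsl_n$ have codimension at least $n-1$, and that its nontrivial representations have dimension at least $n$.

Let $P'=\{y\in P:\fsl_n\subset\fp_y\}$. For $y\in P'$, the $\fsl_n$-module $\fp/\fp_y$ has dimension less than $n$, so is trivial. The only $\fsl_n$-invariant polynomial fields are the multiples of the Euler field. Complete reducibility then gives $\fp'\subset\fp_y$. In particular, $P'$ is $G_p$-invariant.

We claim that $P'=P$. For $\dim W\leq2n-2$ this follows from the bound on codimension. For $\dim W=2n-1$, the same bound gives $P\cap\partial W\subset P'$. Since $W$ has no closed component, it suffices to show that the closed set $P'$ is open in $P$. We argue as in \cite{Stowe}. Suppose that $y_j\in P\setminus P'$ converge to $y\in P'$. After normalization, a subsequence of the maps $A\mapsto\widehat A(y_j)$ converges to a nonzero $1$-cocycle $\fsl_n\to T_yW$. The vectors $\widehat{\partial_k}(y)$ span a copy of the standard representation in $T_yW$, and an invariant complement is trivial for dimension reasons. By Whitehead's lemma, the cocycle is a coboundary, so it has rank $n$. But each map $A\mapsto\widehat A(y_j)$ has rank at most $n-1$. This proves the claim.

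Thus the fields $\widehat A$, $A\in\fsl_n$, vanish on $P$. At $y\in P$, the derivative of $\widehat A$ along $\widehat{\partial_v}$ is $\widehat{\partial_{Av}}(y)$. So near $y$, suitable $n$ components of these fields cut out a smooth submanifold that contains $P$ and is transverse to the $\widehat{\partial_k}$. It coincides with $P$ near $y$, since each meets the local orbits of the $\widehat{\partial_k}$ exactly once. Hence $P$ is smooth, and $W_1=G\times_{G_p}P$.

Finally, since $\fp'$ acts trivially on $P$, each $X\in\fp$ acts on $P$ as $\mathrm{tr}(DX_p)\,\Xi$, for a single $G_p$-invariant field $\Xi$. So $G_p$ acts through the surjection $G_p\to\pi\times\bR$ given by $g\mapsto([g],\log\det Dg_p)$. The volume form identifies $G\times_{G_p}P$ with $M(P,\Xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bordism}]
By Corollary \ref{cor} we may work with $G$. Send an action on a closed oriented $d$-manifold $W$ to the pair $(W_0,P)$ of Lemma \ref{bundle}, where $P$ is oriented as a fiber and carries its action of $\pi$. This is additive. Applying the lemma to a null-bordism, with its closed components discarded, shows that boundaries go to boundaries. We obtain a homomorphism
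\[ \Delta(d,G)\to\Omega_d\oplus\Delta(d-n,\pi). \]
It has a right inverse, given by $(W_0,P)\mapsto W_0\sqcup M(P,0)$. This is also a left inverse, because $M(P\times[0,1],s\Xi)$, with $s$ the coordinate on $[0,1]$, is a bordism from $M(P,0)$ to $M(P,\Xi)$. For $W=M$, the set $W_0$ is empty and $P$ is a point.
\end{proof}

\subsection*{Discussion: regularity and presentations}
Theorem \ref{main} has no analogue for actions by homeomorphisms. On spheres, blowing up an orbit of a countable dense group produces discontinuous actions; see \cite{GC}. On the other hand, Sections \ref{sec:thompson} and \ref{sec:support} apply to $C^1$ actions. Infinitely many derivatives are used only in Proposition \ref{flows} and afterwards.

\begin{problem}
Can $\Lambda$ be chosen so that each of its $C^1$ actions on a compact manifold extends to a continuous action of $G$?
\end{problem}

Our group satisfies infinitely many relations, and the proof does not reduce them to finitely many.

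\begin{problem}
Does $\Diff_0(M)$ have a finitely presented subgroup satisfying the conclusion of Theorem \ref{main}?
\end{problem}

\end{document}
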